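\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\def\La{\Lambda}
\def\De{\Delta}
\def\de{\delta}
\def\si{\sigma}
\def\tmix{t_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Synchronization in disordered Ising networks]{Synchronization times of disordered Ising networks under weak spatial mixing}
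\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies the Glauber dynamics of ferromagnetic Ising models on $\Z^d$, $d\ge2$, with independent random fields and couplings. The only hypothesis is weak spatial mixing in expectation. It is shown that trajectories driven by the same thermal noise then synchronize at the rate predicted for the Griffiths phase: Averaged over the disorder, the probability of disagreement at a site is at most $\exp(-c(\log t)^{d/(d-1)})$ at time $t$. On $N$ sites, the mixing time is at most $\exp(C(\log N)^{(d-1)/d})$ with high probability. Previously, bounds of this type required strong spatial mixing, and weak spatial mixing was known to give algebraic relaxation and polynomial mixing from a warm start. Both bounds are optimal for diluted ferromagnets. For Gaussian fields below the critical temperature of the pure model, they are optimal up to an iterated logarithm in the exponent. As an example, the planar Gaussian random-field Ising model is shown to mix in time $\exp(O(\sqrt{\log N}\,))$ at every positive temperature, for every strength of the disorder, and with any boundary condition.
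\end{abstract}

\maketitle

\section{Introduction}

A disordered magnet is a network with two sources of randomness: a frozen environment of fields and couplings, and the thermal noise that moves the spins. Even where the equilibrium state is unique, the environment contains rare regions that resemble a pure magnet at low temperature. Such a region of diameter $\ell$ has probability about $e^{-\ell^d}$ and remembers its initial state for a time of about $e^{\ell^{d-1}}$. It has therefore been predicted \cite{HF,RSP} that in this {\em Griffiths phase\/} averaged autocorrelations decay like $\exp(-(\log t)^{d/(d-1)})$, up to constants in the exponent. The present work proves the upper bound in this prediction for ferromagnets, assuming only that the averaged influence of a boundary on a distant spin decays quickly.

Fix $d\ge2$ and $\beta>0$, and write $\kappa=(d-1)/d$. Let $\La$ be a subset of $\Z^d$ or a torus $(\Z/n\Z)^d$, with nearest-neighbour edges. Distances are measured in the $\ell^\infty$-norm, $B(x,\ell)$ is the set of sites of $\La$ within distance $\ell$ of $x$, and $\partial A$ is the set of sites in $\La\setminus A$ that have a neighbour in $A$. The {\em environment\/} consists of couplings $J_{xy}\in[0,1]$ and real fields $h_x$, all independent. Its law and expectation are denoted $\bP$ and $\bE$. For finite $A\subset\La$ and $\tau\in\{-1,1\}^\La$, the Gibbs measure $\mu_A^\tau$ lives on the configurations that equal $\tau$ outside $A$, with
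$$
\mu_A^\tau(\si)\ \propto\ \exp\Bigl(\beta\sum\nolimits_{\{x,y\}\cap A\ne\varnothing}J_{xy}\si_x\si_y+\sum\nolimits_{x\in A}h_x\si_x\Bigr)\,,
$$
the first sum ranging over edges of $\La$. A fixed boundary condition outside $\La$ is regarded as part of the fields. The constant configurations are written $+$ and $-$, and $\mu=\lim_{A\uparrow\La}\mu_A^+$. If $J\equiv1$ and the fields are i.i.d.\ non-degenerate Gaussian, of any mean, the model is the {\em Gaussian random-field Ising model\/} (RFIM).

The influence of the boundary of $A$ on the site $x$ is
$$
\De_x(A)=\mu_A^+(\si_x=1)-\mu_A^-(\si_x=1)\,,
$$
so that $\De_x(A)=1$ if $x\notin A$. Write $\De_x(\ell)=\De_x(B(x,\ell))$. Say that {\em weak spatial mixing in expectation\/} holds on $\La$ if, for some $K\ge1$ and $0<\alpha\le1$,
\begin{equation}\tag{WSM}
\bE\,\De_x(\ell)\le K\exp(-\ell^\alpha/K)\quad\forall x\in\La,\ \ell\in\N\,.
\end{equation}
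For the Gaussian RFIM on $\Z^2$, this holds with $\alpha=1$ for all values of the parameters, by theorems of Ding and Xia \cite{DX} and of Aizenman, Harel and Peled \cite{AHP}. On $\Z^d$ it holds, for instance, at strong disorder \cite{CJN}.

In {\em Glauber dynamics}, every site $x$ carries a Poisson clock of rate one. When the clock rings, a uniform variable $\xi\in[0,1]$ is drawn, and $\si_x$ is set to $1$ if $\xi\le\mu^\si_{\{x\}}(\si_x=1)$ and to $-1$ otherwise. Given the environment, the clocks and uniform variables, whose law is denoted $\P$, define a cocycle of random order-preserving maps $\Phi_t$ of $\{-1,1\}^\La$. Say that $x$ is {\em synchronized\/} at time $t$ if $\Phi_t(\si)_x$ does not depend on $\si$. This fails with probability
$$
\rho_x(t)=\P\{\Phi_t(+)_x\ne\Phi_t(-)_x\}\,.
$$
With $P_t$ denoting the transition semigroup, the equilibrium autocorrelation is
$$
C_x(t)=\Cov_\mu(\si_x,P_t\si_x)\le2\rho_x(t)\,.
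$$
For finite $\La$, the mixing time $\tmix$ is the first time at which the law of $\Phi_t(\si)$ is within total variation distance $1/4$ of $\mu$ for every $\si$.

Without disorder, weak spatial mixing implies exponential decay of $\rho_x$, by a theorem of Martinelli and Olivieri \cite{MO}. With disorder, upper bounds of the predicted form were obtained by Cesi, Maes and Martinelli \cite{CMM1,CMM2}, in general up to iterated logarithms; see also \cite{ACCMM}. These works allow non-ferromagnetic interactions, but their hypotheses are of {\em strong\/} mixing type, that is, they control correlations close to arbitrary pinned spins. For the RFIM, the closest result is due to El Alaoui, Eldan, Gheissari and Piana \cite{EEGP}. Under strong spatial mixing in expectation they prove that $\tmix=N^{o(1)}$ on $N$ sites. Under weak spatial mixing in expectation they obtain a weak Poincar\'e inequality, hence algebraic relaxation and polynomial mixing from a warm start. To the author's knowledge, it has remained open whether weak mixing alone gives the predicted relaxation, or even $\tmix=N^{o(1)}$. The first two results show that it does. In both, $c$ and $C$ are positive and depend only on $d,\beta,\alpha,K$.

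\begin{thmx}\label{thmA}
Assume that {\rm (WSM)} holds on $\La\subset\Z^d$, and let $x\in\La$. Then
\begin{enumerate}
\item $x$ synchronizes at the Griffiths rate on average, that is,
$$
\bE\,\rho_x(t)\le\exp\bigl(-c(\log t)^{d/(d-1)}\bigr)\quad\forall t\ge C\,;
$$
\item $x$ synchronizes almost exponentially fast in $\bP$-almost every environment, that is, for all sufficiently large $t$,
$$
\rho_x(t)\le\exp\bigl(-t\,e^{-C(\log t)^{\kappa}}\bigr)\,.
$$
\end{enumerate}
\end{thmx}

Nothing further is assumed about the law of the fields, and the estimates contain no iterated logarithms. The same is true in finite volume.

\begin{thmx}\label{thmB}
Let $\La$ be a torus or a finite subset of $\Z^d$, with $N\ge C$ sites, and assume that {\rm (WSM)} holds on $\La$. Then
$$
\bP\bigl\{\tmix\le\exp\bigl(C(\log N)^{\kappa}\bigr)\bigr\}\ge1-N^{-2}\,.
$$
\end{thmx}

Note that in an i.i.d.\ environment, (WSM) on $\Z^d$ implies (WSM) on all tori, with the same constants: A ball in a torus is either the whole torus or, together with its boundary edges, a copy of a ball in $\Z^d$.

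The third result shows that rare regions do keep trajectories desynchronized for about as long as Theorems \ref{thmA} and \ref{thmB} allow. Denote by $\beta_c$ the critical inverse temperature of the pure Ising model on $\Z^d$.

\begin{thmx}\label{thmC}
Consider the Gaussian RFIM with $\beta>\beta_c$. Then, with positive constants $c,C$ depending on $d$, $\beta$ and the law of the fields,
\begin{enumerate}
\item on $\Z^d$,
$$
\bE\,C_0(t)\ge\exp\bigl(-C(\log t)^{d/(d-1)}\log\log t\bigr)\quad\forall t\ge C\,;
$$
\item on a torus, or a cube with any fixed boundary condition, with $N$ sites,
$$
\lim\nolimits_{N\to\infty}\bP\bigl\{\tmix\ge\exp\bigl(c(\log N/\log\log N)^{\kappa}\bigr)\bigr\}=1\,.
$$
\end{enumerate}
\end{thmx}

Thus, whenever (WSM) holds and $\beta>\beta_c$, the exponents $d/(d-1)$ and $\kappa$ are exact for the Gaussian RFIM. Whether the iterated logarithms in Theorem \ref{thmC} can be removed is not decided here. For diluted ferromagnets they are absent, and so Theorems \ref{thmA}(i) and \ref{thmB} cannot be improved; see Remark \ref{rem:dilute}.

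The starting point of the proof is an idea of Berger, Qian, Wang and Yi \cite{BQWY} concerning finite-state networks in a random environment. They observe that a Markov cocycle contracts exponentially once it contains sufficiently frequent time blocks that are close to a synchronizing, that is, constant map. Nothing needs to be known about the other blocks. On a lattice, a time block can be close to a constant map only site by site, and the environment recurs in space rather than in time. Lemma \ref{lem:amplify} adapts the observation to this situation, and thereby reduces all upper bounds to a tail estimate for a {\em local synchronization time}. For homogeneous monotone systems, reductions of this kind go back to \cite{Holley,MO}. The use of the censoring inequality \cite{PW} to confine the dynamics to a ball follows \cite{MS}.

The tail estimate is the main new step. Weak mixing gives no control near a frozen boundary, so a large region cannot be tiled by blocks that relax quickly. Instead, the region is cut into pieces, and each cut is charged the total influence carried by its sites (Lemma \ref{lem:cut}). A multi-scale count then shows that these charges are of surface order with overwhelming probability.

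The paper is arranged as follows. Section \ref{sec2} collects estimates that hold in every environment. Section \ref{sec3} passes from local to global synchronization. Section \ref{sec4} bounds local synchronization times and proves Theorems \ref{thmA} and \ref{thmB}. Theorem \ref{thmC} is proved in Section \ref{sec5}. Section \ref{sec6} treats the planar Gaussian RFIM, for which all results are unconditional.

\section{Basic properties of Ising networks}\label{sec2}

Throughout this section the environment is fixed and arbitrary. Let $\pi_x$ be the distribution on $\{-1,1\}$ with $\pi_x(\pm1)\propto e^{\pm h_x}$. The following facts are standard. For (i), sample the spins one by one with common uniform variables.

\begin{prop}\label{prop:basic}
Let $A\subset\La$ be finite.
\begin{enumerate}
\item The measures $\mu_A^\tau$ have a coupling $(\si^\tau)_\tau$ that is increasing in $\tau$. In this coupling, $\si^\tau_x\ne\si^{\tau'}_x$ has probability at most $\De_x(A)$.
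\item Under $\mu_A^\tau$, given the spins at any set of other sites, the conditional distribution of $\si_x$, $x\in A$, lies between $e^{-4d\beta}\pi_x$ and $e^{4d\beta}\pi_x$.
\end{enumerate}
\end{prop}

A first consequence is that an intermediate boundary screens influence; compare \cite{MO}.

\begin{lemma}\label{lem:screen}
Let $x\in A\subset D$, with $D$ finite. Then
$$
\De_x(D)\le\De_x(A)\min\Bigl\{1,\sum\nolimits_{z\in\partial A}\De_z(D)\Bigr\}\,.
$$
\end{lemma}

\begin{proof}
Couple $\si^+\ge\si^-$ with laws $\mu_D^+$ and $\mu_D^-$. Then $\De_x(D)$ is the expectation of $\mu_A^{\si^+}(\si_x=1)-\mu_A^{\si^-}(\si_x=1)$. This difference is at most $\De_x(A)$, and it vanishes unless $\si^+$ and $\si^-$ differ on $\partial A$.
\end{proof}

A {\em schedule\/} $\cS$ assigns to each time a set of active sites, in a piecewise constant way, and rings at inactive sites are ignored. Denote by $\rho_x^\cS(t)$ the corresponding probability that $x$ is not synchronized. Write $\rho_x^A(t)$ if the active set equals $A$ at all times.

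\begin{prop}\label{prop:censor}
If every site active in $\cS$ is active in $\cS'$ at the same time, then $\rho_x^{\cS'}(t)\le\rho_x^{\cS}(t)$. In particular, $\rho_x(t)$ is non-increasing in $t$.
\end{prop}

\begin{proof}
The censoring inequality \cite[Thm.~1.1]{PW} states that, in a finite monotone spin system started from $+$, omitting some updates from a given sequence makes the resulting law stochastically larger. Condition on the ring times, and apply it to both $+$ and $-$. This gives the claim when finitely many sites are active, since $\rho_x(t)=\P\{\Phi_t(+)_x=1\}-\P\{\Phi_t(-)_x=1\}$. In general, intersect both schedules with $B(x,\ell)$ and let $\ell\to\infty$. Almost surely, the spin at $x$ at time $t$ depends on finitely many rings only.
\end{proof}

For finite $A$, let $\cR(A)$ be the relaxation time for the worst boundary condition, that is, the smallest number $\cR\ge1$ such that
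$$
\Var_{\mu_A^\tau}f\le\cR\,\cE(f)\quad\forall\tau,f\,,\qquad\text{where }\ \cE(f)=\sum\nolimits_{x\in A}\mu_A^\tau(\Var_xf)\,.
$$
Here $\Var_x$ is the conditional variance given all spins other than $\si_x$. Clearly $\cR(\varnothing)=\cR(\{x\})=1$. By tensorization, $\cR(A\cup A')=\max\{\cR(A),\cR(A')\}$ whenever $A$ and $A'$ are disjoint and not adjacent.

The next lemma bounds the cost of cutting $A$ along a set $Y$. It combines the usual comparison with two-block dynamics \cite{Mar} with a bound on a free energy by an expected number of disagreements, in the spirit of \cite{AP}.

\begin{lemma}\label{lem:cut}
Let $Y\subset D\subset A$, with $A$ finite. Then
$$
\cR(A)\le64\exp\Bigl(16d\beta\sum\nolimits_{x\in Y}\De_x(D)\Bigr)\max\{\cR(D),\cR(A\setminus Y)\}\,.
$$
\end{lemma}

\begin{proof}
Write $\Sigma=\sum_{x\in Y}\De_x(D)$. Let $\nu,\nu'$ be the marginals on $Y$ of $\mu_D^\eta,\mu_D^{\eta'}$, for arbitrary $\eta,\eta'$, and let $g=\log(\nu/\nu')$. Flipping the spin at $x\in Y$ multiplies each of $\nu$ and $\nu'$ by $e^{-2h_x\si_x}$ times a factor in $[e^{-4d\beta},e^{4d\beta}]$. Hence it changes $g$ by at most $8d\beta$. By Proposition \ref{prop:basic}(i), the relative entropies satisfy
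$$
H(\nu|\nu')+H(\nu'|\nu)=\nu(g)-\nu'(g)\le8d\beta\Sigma\,.
$$
The Bretagnolle--Huber inequality $1-\|\nu-\nu'\|_{\rm TV}\ge\frac12e^{-H(\nu|\nu')}$, see \cite[Lem.~2.6]{Tsy}, now yields $\|\nu-\nu'\|_{\rm TV}\le1-p$, with $p=\frac12e^{-8d\beta\Sigma}$.

Fix $\tau$. Let $E_0$ and $E_1$ be the orthogonal projections in $L^2(\mu_A^\tau)$ that resample $D$ and $A\setminus Y$, respectively. The Markov kernel $E_0E_1$ first resamples $D$, and its output depends only on the resulting spins in $Y$. Any two of its rows are therefore at total variation distance at most $1-p$. On functions of mean zero, its spectral radius is thus at most $1-p$. This radius equals that of $E_1E_0E_1$, which is $\|E_0E_1\|^2$. Consequently, for $f$ of mean zero,
$$
\frac p2\|f\|\le\bigl(1-\sqrt{1-p}\,\bigr)\|f\|\le\|f-E_0E_1f\|\le\|f-E_0f\|+\|f-E_1f\|\,.
$$
Finally, $\|f-E_0f\|^2\le\cR(D)\cE(f)$ and $\|f-E_1f\|^2\le\cR(A\setminus Y)\cE(f)$, and $16/p^2=64e^{16d\beta\Sigma}$.
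\end{proof}

\begin{cor}\label{cor:crude}
Let $A$ be finite, and $b=\log64+16d\beta$. Then
\begin{enumerate}
\item $\cR(A)\le e^{b|X|}\cR(A\setminus X)$ for every $X\subset A$;
\item $\cR(A)\le\exp(2db\,s^{d-1})$ if $A$ lies in a cube of $\Z^d$ of side $s$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), remove the sites $x\in X$ one at a time, using Lemma \ref{lem:cut} with $Y=D=\{x\}$. For (ii), remove $d$ central hyperplanes, which contain at most $ds^{d-1}$ sites. The remaining pieces are not adjacent, and each lies in a cube of side at most $s/2$. Iterate, and note that $\sum_{j\ge0}2^{-j(d-1)}\le2$.
\end{proof}

Relaxation times control synchronization, uniformly in the fields.

\begin{lemma}\label{lem:burn}
Let $x\in A$ and $|A|\le m$. If $t\ge(4d\beta+5)m\,\cR(A)$ then $\rho_x^A(t)\le\De_x(A)+2e^{-m}$.
\end{lemma}

\begin{proof}
Run the dynamics in $A$ from a configuration $\tau$. By time $3m$ all clocks in $A$ have rung, except with probability $me^{-3m}\le e^{-2m}$. Condition on such ring times, and apply Proposition \ref{prop:basic}(ii) to the last update of each site. This shows that the law at time $3m$ is at most $e^{4d\beta m}\prod_{y\in A}\pi_y$, which in turn is at most $e^{8d\beta m}\mu_A^\tau$. Its density therefore has $L^2$-norm at most $e^{4d\beta m}$. At time $t$, the total variation distance from $\mu_A^\tau$ is at most
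$$
e^{-2m}+e^{4d\beta m}e^{-(t-3m)/\cR(A)}\le2e^{-2m}\le e^{-m}\,.
$$
Apply this with $\tau=+$ and $\tau=-$.
\end{proof}

\section{From local to global synchronization}\label{sec3}

Again the environment is fixed. Given $L\in\N$, let $R=6(d+1)^2L$. Call a site $y$ {\em $(L,T)$-fast\/} if
\begin{equation}\label{eq:fast}
\rho_y^{B(y,L)}(T)\le e^{-1}(2R+1)^{-d}\,.
\end{equation}
The least such $T$ is the local synchronization time of $y$ at scale $L$. Condition \eqref{eq:fast} says that a time block of length $T$ is, at $y$, a small perturbation of a constant map. As in \cite{BQWY}, such blocks can be multiplied.

\begin{lemma}\label{lem:amplify}
Let $x\in\La$ and $k\in\N$. If $\La$ is a torus, assume that its side is at least $6(d+1)L$. If all sites in $B(x,kR)$ are $(L,T)$-fast, then
$$
\rho_x\bigl(k(d+1)T\bigr)\le e^{-k}\,.
$$
\end{lemma}

\begin{proof}
Mark points of $\Z$, or of $\Z/n\Z$, with consecutive gaps between $3L$ and $6L$, and colour them cyclically with $0,\ldots,d$. On the torus this is possible because $[n/(6L),n/(3L)]$ contains a multiple of $d+1$. Let the wall $W_j$ consist of the sites that have a coordinate marked with colour $j$. An interval of length $2L$ contains at most one mark. Hence every ball $B(y,L)$ misses at least one of the $d+1$ walls.

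Consider a schedule consisting of $k$ rounds. Each round has phases $j=0,\ldots,d$ of duration $T$, and the active set in phase $j$ is $\La\setminus W_j$. Let $\Psi$ be the random map produced by one round. Since no information crosses the frozen wall, each phase has range at most $6(d+1)L$. Thus $\Psi(\si)_y$ depends on $\si$ only through its restriction to $B(y,R)$.

Let $F_y$ be the event that $\si\mapsto\Psi(\si)_y$ is not constant. Choose $j$ with $B(y,L)\cap W_j=\varnothing$, and discard all rings of the round except those in $B(y,L)$ during phase $j$. Proposition \ref{prop:censor} shows that $\P(F_y)\le\rho_y^{B(y,L)}(T)$.

Let $D_i(y)$ be the probability that the trajectories from $+$ and $-$ differ at $y$ after $i$ rounds. For them to differ, $F_y$ must occur in round $i$, and they must have differed in $B(y,R)$ after round $i-1$. These two events are independent. For fast $y$, therefore,
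$$
D_i(y)\le\P(F_y)\sum\nolimits_{z\in B(y,R)}D_{i-1}(z)\le e^{-1}\max\nolimits_{z\in B(y,R)}D_{i-1}(z)\,.
$$
Induction gives $D_k(x)\le e^{-k}$. By Proposition \ref{prop:censor}, the same bound holds for the uncensored dynamics.
\end{proof}

\section{Local synchronization times under weak spatial mixing}\label{sec4}

Assume (WSM) throughout this section. Constants $C_1,C_2,\ldots$ depend only on $d,\beta,\alpha,K$, and so does the meaning of ``$V$ is large''. The goal is the following tail estimate.

\begin{lemma}\label{lem:local}
Let $V\in\N$ be large, $L=V^2$, and $T=\exp(C_1V^\kappa)$. If $\La$ is a torus, assume that its side is at least $6(d+1)L$. Then
$$
\bP\{y\text{ is not }(L,T)\text{-fast}\}\le e^{-V}\quad\forall y\in\La\,.
$$
\end{lemma}

The proof takes place inside $B(y,2V^2)$. On a torus this ball is a copy of a cube in $\Z^d$, so it suffices to consider $\La\subset\Z^d$.

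Below, $\ell$ ranges over powers of $2$, and an {\em $\ell$-cube\/} is a set $\ell z+[0,\ell)^d$ with $z\in\Z^d$. Let $\de(\ell)=\exp(-\ell^\alpha/(2K))$, and call a site $x$ {\em $\ell$-bad\/} if $\De_x(\ell)>\de(\ell)$. By Markov's inequality, this has probability at most $K\de(\ell)$. Put $c_1=(9\cdot4^dK)^{-1}$, and fix a power $\ell_0$ of $2$ so large that $K\ell^d\de(\ell)\le\exp(-\ell^\alpha/(3K))$ for all $\ell\ge\ell_0$, and
\begin{equation}\label{eq:ell0}
\sum\nolimits_{\ell\ge\ell_0}(2\ell+3)^d\de(\ell)\le\frac12\,,\qquad c_1\ell_0^\alpha\ge2^d\sum\nolimits_{j\ge1}2^{-j\alpha}\ge1\,.
\end{equation}
The events that an $\ell$-cube contains an $\ell$-bad site are independent for cubes whose indices $z$ are congruent modulo $4$. Hence, for $\ell\ge\ell_0$,
\begin{equation}\label{eq:cubes}
\bP\{n\text{ given }\ell\text{-cubes all contain an }\ell\text{-bad site}\}\le\exp(-3c_1n\ell^\alpha)\,.
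\end{equation}
Let $r$ be the smallest power of $2$ with $r^\alpha\ge(\log V)^2$, and let
$$
s=\lceil V^{1/d}\rceil\,,\qquad S=sr^d\,.
$$
Note that $r$ is at most a power of $\log V$. Call a site {\em persistent\/} if it is $\ell$-bad for every $\ell$ with $\ell_0\le\ell\le r$. A single $r$-bad site is unlikely, but it may come with many others at no further cost in \eqref{eq:cubes}. Persistent sites, by contrast, are paid for by volume.

\begin{lemma}\label{lem:persistent}
Let $V$ be large, and $Q\subset\La$ with $|Q|\le V^2$. With probability at least $1-e^{-2V}$, the set $Q$ contains at most $C_2V$ persistent sites.
\end{lemma}

\begin{proof}
For $\ell_0\le\ell\le r$, let $\cZ_\ell$ be the family of $\ell$-cubes that contain a persistent site of $Q$, and let $n_\ell=\#\cZ_\ell$. Put $M=3V/c_1$ and $C_2=3\ell_0^d/c_1$. If there are more than $C_2V$ persistent sites, then $n_{\ell_0}>M$. In that case choose $\ell$ so as to maximize $n_\ell\ell^\alpha$, and write $n=n_\ell$. Then
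\begin{equation}\label{eq:profile}
n\ell^\alpha>M\,,\qquad n_{\ell'}\le n(\ell/\ell')^\alpha\quad\text{for }\ell\le\ell'\le r\,.
\end{equation}
For given $\ell$ and $n$, count the families $\cZ_\ell$ compatible with \eqref{eq:profile}, starting from the largest scale. At most $V^2$ of the $r$-cubes meet $Q$. The number of choices for $\cZ_r$ is therefore at most
$$
(V^2+1)^{n(\ell/r)^\alpha}\le\exp(c_1n\ell^\alpha)\,,
$$
because $r^\alpha\ge(\log V)^2$. Given $\cZ_{\ell'}$, the family $\cZ_{\ell'/2}$ is a subset of its $2^dn_{\ell'}$ children. By \eqref{eq:profile} and \eqref{eq:ell0}, the number of choices made in descending from $r$ to $\ell$ is at most
$$
\exp\Bigl(2^dn\sum\nolimits_{j\ge1}2^{-j\alpha}\Bigr)\le\exp(c_1n\ell^\alpha)\,.
$$
Every cube in $\cZ_\ell$ contains an $\ell$-bad site. By \eqref{eq:cubes}, the probability in question is thus at most
$$
\sum\nolimits_{\ell_0\le\ell\le r}\ \sum\nolimits_{n>M/\ell^\alpha}e^{-c_1n\ell^\alpha}\le2(1+\log_2r)\,e^{-3V}\le e^{-2V}\,.\qedhere
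$$
\end{proof}

For a cube of side $S$, Corollary \ref{cor:crude}(ii) bounds $\log\cR$ by $V^\kappa$ times a power of $\log V$. The next lemma removes that power.

\begin{lemma}\label{lem:cube}
Let $V$ be large, and let $Q$ be the intersection of $\La$ with a cube of side at most $S$. Then $\cR(Q)\le\exp(C_3V^\kappa)$ with probability at least $1-e^{-2V}$.
\end{lemma}

\begin{proof}
Since $|Q|\le S^d\le V^2$, Lemma \ref{lem:persistent} applies. Assume that $Q$ has at most $C_2V$ persistent sites. For $a\in\Z/s\Z$, let the grid $G_a$ consist of the sites that have a coordinate congruent to $a$ modulo $s$. Put $D=Q\setminus G_0$ and $u(x)=\De_x(D)$, so that $u=1$ on $G_0$.

Call $x\in Q$ exceptional if it is persistent or if $B(x,r+1)\not\subset D$. The number of sites of the second kind is at most
$$
dS^{d-1}(S/s+4)(2r+3)\le V\,,
$$
because the left side is at most $V^\kappa$ times a power of $\log V$. Every other site $x\in Q$ has a scale $\ell_x\in[\ell_0,r]$ at which it is not bad, and by Lemma \ref{lem:screen},
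$$
u(x)\le\de(\ell_x)\sum\nolimits_{z\in B(x,\ell_x+1)}u(z)\,.
$$
Sum this over all non-exceptional $x$. By \eqref{eq:ell0}, each $z\in Q$ receives a total coefficient of at most $1/2$. Since $u\le1$ at the exceptional sites, it follows that
$$
\sum\nolimits_{x\in Q}u(x)\le2(C_2+1)V\,.
$$
Each site lies in at most $d$ of the $s$ grids, so there exists $a$ with
\begin{equation}\label{eq:cheap}
\sum\nolimits_{x\in Q\cap G_a}u(x)\le2d(C_2+1)V/s\le2d(C_2+1)V^\kappa\,.
\end{equation}
Split $Q\cap G_a$ into $X=Q\cap G_a\cap G_0$ and $Y=D\cap G_a$. Remove $X$ by Corollary \ref{cor:crude}(i), and then apply Lemma \ref{lem:cut} to $Y\subset D\subset Q\setminus X$. As $u=1$ on $X$, this gives
$$
\cR(Q)\le64\exp\Bigl(b\sum\nolimits_{x\in Q\cap G_a}u(x)\Bigr)\max\{\cR(Q\setminus G_0),\cR(Q\setminus G_a)\}\,.
$$
Both $Q\setminus G_0$ and $Q\setminus G_a$ consist of non-adjacent pieces lying in cubes of side $s\le2V^{1/d}$. The claim follows from \eqref{eq:cheap} and Corollary \ref{cor:crude}(ii).
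\end{proof}

It remains to surround $y$ by a region that screens it from the outside and can be cut cheaply into such cubes.

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\cC$ consist of $y$ and all sites that can be reached from $y$ by a nearest-neighbour path whose sites, apart from $y$, are $r$-bad. No site of $\partial\cC$ is $r$-bad. Suppose that $\cC$ meets at least $V$ of the $r$-cubes. Then there is a connected family of $V$ such cubes, including that of $y$, in which all other cubes contain an $r$-bad site. There are at most $(2de)^V$ candidates for this family. By \eqref{eq:cubes}, the probability is at most
$$
(2de)^V\exp\bigl(-3c_1(V-1)r^\alpha\bigr)\le e^{-2V}\,.
$$
Hence, by Lemma \ref{lem:cube}, the following hold outside an event of probability $e^{-2V}+(2V^2+1)^de^{-2V}\le e^{-V}$:
\begin{enumerate}
\item[(a)] $\cC$ meets fewer than $V$ of the $r$-cubes;
\item[(b)] $\cR(Q\cap\La)\le\exp(C_3V^\kappa)$ for all cubes $Q\subset y+[-V^2,V^2]^d$ of side $S-1$.
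\end{enumerate}

Assume (a) and (b), and let $U=\bigcup_{x\in\cC}B(x,r+1)$. Then $|U|\le V(5r)^d$ and $U\subset B(y,(V+2)r)$. For $a\in\Z/S\Z$, let $G'_a$ consist of the points of $\Z^d$ that have a coordinate congruent to $a$ modulo $S$. By averaging, choose $a$ such that $X=U\cap G'_a$ satisfies
$$
|X|\le d|U|/S\le d5^dV/s\le d5^dV^\kappa\,.
$$
The complement of $G'_a$ consists of non-adjacent cubes of side $S-1$. Let $A$ be the union of $X$ and the sets $Q\cap\La$, where $Q$ ranges over those of the cubes that meet $U$. These cubes lie in $y+[-V^2,V^2]^d$, and $U\subset A\subset B(y,L)$. By Corollary \ref{cor:crude}(i) and (b),
$$
\cR(A)\le\exp\bigl((d5^db+C_3)V^\kappa\bigr)\,.
$$
Moreover, $B(z,r)\subset A$ for every $z\in\partial\cC$. Two applications of Lemma \ref{lem:screen} yield
$$
\De_y(A)\le\sum\nolimits_{z\in\partial\cC}\De_z(A)\le\sum\nolimits_{z\in\partial\cC}\De_z(r)\le2dVr^d\exp\bigl(-(\log V)^2/(2K)\bigr)\,.
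$$
Let $C_1=d5^db+C_3+1$ and $m=(2V^2+1)^d$. For large $V$, Lemma \ref{lem:burn} applies at time $T$. Together with Proposition \ref{prop:censor} it gives
$$
\rho_y^{B(y,L)}(T)\le\rho_y^A(T)\le\De_y(A)+2e^{-m}\,.
$$
The right side tends to zero faster than any power of $V$, whereas the threshold in \eqref{eq:fast} is of order $V^{-2d}$. Thus $y$ is $(L,T)$-fast.
\end{proof}

Both upper bounds now follow by choosing $V$ appropriately. In each case $L$ and $T$ are as in Lemma \ref{lem:local}, and $R=6(d+1)^2V^2$.

\begin{proof}[Proof of Theorem \ref{thmA}]
To prove (i), take $k=V=\lfloor(\log t/(2C_1))^{1/\kappa}\rfloor$. Then $T\le\sqrt t$, so $k(d+1)T\le t$ for large $t$. By Lemmas \ref{lem:amplify} and \ref{lem:local}, and since $\rho_x$ is non-increasing,
$$
\bE\,\rho_x(t)\le e^{-V}+(2VR+1)^de^{-V}\le e^{-V/2}\,.
$$

To prove (ii), take $V=2dj$ for $j\in\N$. The probability that some site of $B(x,2^{j+1}R)$ is not $(L,T)$-fast is at most $(2^{j+2}R+1)^de^{-2dj}$ for large $j$, and this is summable. By the Borel--Cantelli lemma, almost surely all those sites are fast for all large $j$. For $2^j\le t<2^{j+1}$, Lemma \ref{lem:amplify} then yields
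$$
\rho_x(t)\le\exp\Bigl(-\Bigl\lfloor\frac{t}{(d+1)T}\Bigr\rfloor\Bigr)\,,
$$
where $T=\exp(C_1(2dj)^\kappa)$ and $j\le\log_2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $V=\lceil3\log N\rceil$ and $k=\lceil\log(4N)\rceil$. For large $N$, the condition on the side of a torus is satisfied. With probability at least $1-Ne^{-V}\ge1-N^{-2}$, all sites are $(L,T)$-fast. In that case, by Lemma \ref{lem:amplify}, the map $\Phi_{k(d+1)T}$ is constant except with $\P$-probability $Ne^{-k}\le1/4$. Hence $\tmix\le k(d+1)T\le\exp(C(\log N)^\kappa)$.
\end{proof}

\section{Desynchronization in rare regions}\label{sec5}

This section proves Theorem \ref{thmC} by the classical rare-region argument; compare \cite{ACCMM,CMM1,RSP}. The one additional point is that suitable fields can imitate a free boundary.

Let $Q$ be a cube of odd side $\ell$, and $M=\sum_{x\in Q}\si_x$. Let $\nu$ be the Ising measure on $Q$ with $J\equiv1$, zero field and free boundary. For every $\beta>\beta_c$ there exists $c_0>0$ such that, for all large $\ell$,
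\begin{equation}\label{eq:LD}
\nu(|M|=1)\le\exp(-c_0\ell^{d-1})\,.
\end{equation}
This surface-order large deviation estimate is proved in \cite{CGMS} for $d=2$, and follows from \cite{Pis} and \cite{Bod} for $d\ge3$.

Consider the Gaussian RFIM, and assume that $Q\cup\partial Q$ contains no boundary site of $\La$. On a torus, assume that the side exceeds $\ell+2$. Let $n_x$ be the number of neighbours of $x$ outside $Q$, and define
$$
\Omega_Q=\bigl\{h_y\ge h_*\ \ \forall y\in\partial Q\,,\quad|h_x+\beta n_x|\le\eta/\ell\ \ \forall x\in Q\bigr\}\,.
$$
For fixed $h_*,\eta>0$ and large $\ell$, clearly
\begin{equation}\label{eq:cost}
\bP(\Omega_Q)\ge\exp(-C\ell^d\log\ell)\,.
\end{equation}

\begin{lemma}\label{lem:rare}
There exist $h_*,\eta>0$ such that, for all large odd $\ell$, the following holds on $\Omega_Q$. If $f$ is the indicator of $\{M>0\}$ and $t\le\exp(c_0\ell^{d-1}/3)$, then
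$$
\Cov_\mu(f,P_tf)\ge\frac12\Var_\mu f\ge\frac18\exp(-c_0\ell^{d-1}/4)\,.
$$
\end{lemma}

\begin{proof}
Consider first a finite-volume Gibbs measure in a set containing $Q\cup\partial Q$. Let $\mu'$ be the Gibbs measure outside $Q$ obtained by deleting the edges that meet $Q$. The marginal on $Q$ has a density with respect to $\nu$ proportional to
$$
\exp\Bigl(\sum\nolimits_{x\in Q}(h_x+\beta n_x)\si_x\Bigr)\,
\mu'\Bigl(\exp\Bigl(\beta\sum\nolimits_{x\in Q,\,y\in\partial Q,\,x\sim y}\si_x(\si_y-1)\Bigr)\Bigr)\,.
$$
The first factor lies between $\exp(\pm\eta\ell^{d-1})$. Each $y\in\partial Q$ has one neighbour in $Q$, so the exponent in the second factor has modulus at most $2\beta Z$, where $Z$ counts the minus spins on $\partial Q$. By Proposition \ref{prop:basic}(ii), under $\mu'$ the variable $Z$ is dominated by a binomial variable with $2d\ell^{d-1}$ trials and success probability $q=e^{4d\beta-2h_*}$. The second factor therefore lies between $\exp(\pm2dqe^{2\beta}\ell^{d-1})$. For small $\eta$ and large $h_*$, the normalized density lies between $\exp(\pm c_0\ell^{d-1}/4)$. By passing to the limit, the same is true for $\mu$.

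As $\nu(M>0)=\nu(M<0)=1/2$, it follows that $\Var_\mu f\ge\frac14\exp(-c_0\ell^{d-1}/4)$. By \eqref{eq:LD}, also $\mu(M=1)\le\exp(-3c_0\ell^{d-1}/4)$. For the stationary dynamics to pass from $M>0$ to $M<0$, a clock in $Q$ must ring while $M=1$. Hence
$$
\Cov_\mu(f,P_tf)\ge\Var_\mu f-t\ell^d\mu(M=1)\,,
$$
and for large $\ell$ the last term is at most $\frac12\Var_\mu f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
To prove (i), let $\ell$ be the smallest odd integer with $t\le\exp(c_0\ell^{d-1}/3)$. The functions $f$, $M$ and $M-2f$ are increasing, and $P_t$ preserves this property. The FKG inequality and reversibility give
$$
4\Cov_\mu(f,P_tf)\le\Cov_\mu(M,P_tM)=\Var_\mu(P_{t/2}M)\le\ell^d\sum\nolimits_{x\in Q}C_x(t)\,.
$$
Since $C_x(t)\ge0$ in every environment, translation invariance and Lemma \ref{lem:rare} yield
$$
\ell^{2d}\,\bE\,C_0(t)\ge\tfrac12\bP(\Omega_Q)\exp(-c_0\ell^{d-1}/4)\,.
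$$
Now (i) follows from \eqref{eq:cost}.

To prove (ii), let $\ell$ be the largest odd integer for which the right side of \eqref{eq:cost} is at least $N^{-1/2}$. Then $\ell^d$ is of order $\log N/\log\log N$. The set $\La$ contains at least $cN/\ell^d$ disjoint admissible copies of $Q\cup\partial Q$. With probability tending to one, $\Omega_Q$ occurs for one of them. By Lemma \ref{lem:rare}, the spectral gap $\lambda$ then satisfies $e^{-\lambda t}\ge1/2$ for $t=\exp(c_0\ell^{d-1}/3)$. The standard bound $\tmix\ge(\log2)/\lambda$ shows that $\tmix\ge t$.
\end{proof}

\begin{remark}\label{rem:dilute}
Suppose instead that $h\equiv0$ and that the $J_{xy}$ are i.i.d., taking each of the values $0$ and $1$ with positive probability. Replace $\Omega_Q$ by the event that $J=1$ inside $Q$ and $J=0$ on all edges leaving $Q$. This event has probability at least $e^{-C\ell^d}$, and on it the marginal on $Q$ equals $\nu$. The proof above then gives Theorem \ref{thmC} without iterated logarithms; for the autocorrelation this is known from \cite{ACCMM,CMM2}. If the edges with $J=1$ form a subcritical percolation, then (WSM) holds for every $\beta$. Thus Theorems \ref{thmA}(i) and \ref{thmB} are optimal up to constants.
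\end{remark}

\section{An example}\label{sec6}

Consider the Gaussian RFIM in the plane. By \cite{AHP,DX}, for every $\beta>0$ and every mean and positive variance of the fields, there exists $K$ with
\begin{equation}\label{eq:planar}
\bE\,\De_0(\ell)\le\psi(\ell):=Ke^{-\ell/K}\quad\forall\ell\in\N\,,
\end{equation}
where the influence is computed in $\Z^2$. Theorem \ref{thmA} therefore applies on $\Z^2$, and Theorem \ref{thmB} on tori. To cover rectangles, (WSM) must be verified near the boundary as well. As in \cite{MOS}, the reason it holds there is that the boundary is one-dimensional.

\begin{lemma}\label{lem:rect}
For the planar Gaussian RFIM, {\rm (WSM)} holds with $\alpha=1/2$ on every rectangle $\La$, with a constant that depends neither on $\La$ nor on the fixed boundary condition, which may be free.
\end{lemma}

\begin{proof}
Fix $x\in\La$ and a large $L$. Let $w=\lfloor\sqrt L\rfloor$ and $m=\lfloor L/(3w)\rfloor-1$, and let $\Gamma_j$ be the set of sites of $\La$ at distance exactly $3jw$ from $x$. For $1\le j\le m$, let $a_j$ be the largest total variation distance between the marginals on $\Gamma_j$ of two measures $\mu^\tau_{B(x,3(j+1)w-1)}$. Under $\mu^\tau_{B(x,L)}$, the spins on $\Gamma_{m+1},\ldots,\Gamma_1,\{x\}$ form a Markov chain whose kernels do not depend on $\tau$. Hence
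$$
\De_x(L)\le\prod\nolimits_{j=1}^ma_j\,.
$$

Let $e(y)$ be the distance from $y$ to $\Z^2\setminus\La$. Discard every $j$ for which a side of the square bounding $B(x,3jw)$ lies on a lattice line that meets $\La$ at distance at most $w+2$ from the parallel side of $\La$. At most four values of $j$ are discarded. For each other $j$ and each $i\le w+2$, at most $8$ sites $y\in\Gamma_j$ have $e(y)=i$.

Fix $H\ge2$ with $8\sum_{i>H}\psi(i-2)\le1/4$. Split $\Gamma_j$ into $\Gamma'=\{y\in\Gamma_j:e(y)\le H\}$ and $\Gamma''=\Gamma_j\setminus\Gamma'$, and let
$$
\Sigma_j=\sum\nolimits_{y\in\Gamma''}\De_y\bigl(\min\{w,e(y)-2\}\bigr)\,.
$$
The balls in this sum contain no boundary site of $\La$, so \eqref{eq:planar} applies to them. For large $L$, therefore, $\bE\,\Sigma_j\le1/4+8L\psi(w)\le1/2$. The variables $\Sigma_j$ are independent, since they depend on disjoint sets of fields.

By Proposition \ref{prop:basic}(i) and Lemma \ref{lem:screen}, any two of the marginals on $\Gamma''$ are at distance at most $\Sigma_j$. Given the spins on $\Gamma''$, Proposition \ref{prop:basic}(ii) and $|\Gamma'|\le8H$ show that every conditional law on $\Gamma'$ is at least $p\prod_{y\in\Gamma'}\pi_y$, with $p=e^{-64\beta H}$. Thus $a_j\le1-p\max\{0,1-\Sigma_j\}$, and
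$$
\bE\,\De_x(L)\le(1-p/2)^{m-4}\,.
$$
Since $m\ge\sqrt L/3-2$, this proves the lemma.
\end{proof}

The exponents in Theorems \ref{thmA} and \ref{thmB} do not depend on $\alpha$, so nothing is lost in passing to rectangles. Combined with Theorem \ref{thmC}, they yield

\begin{cor}\label{cor:planar}
Consider the planar Gaussian RFIM, with any $\beta>0$ and any mean and positive variance of the fields.
\begin{enumerate}
\item On $\Z^2$, $\bE\,C_0(t)\le2\,\bE\,\rho_0(t)\le\exp(-c(\log t)^2)$ for all large $t$.
\item On a torus, or a rectangle with any fixed boundary condition, with a large number $N$ of sites, $\tmix\le\exp(C\sqrt{\log N}\,)$ with probability at least $1-N^{-2}$.
\item If $\beta>\beta_c$, then $\bE\,C_0(t)=\exp\bigl(-(\log t)^{2+o(1)}\bigr)$ on $\Z^2$. On tori and squares, $\tmix=\exp\bigl((\log N)^{1/2+o(1)}\bigr)$ with probability tending to one.
\end{enumerate}
\end{cor}

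\begin{remark}
In the plane, weak and strong mixing are closely related \cite{MOS}, so Corollary \ref{cor:planar}(i) might also be reached by verifying the hypotheses of \cite{CMM2}. For $d\ge3$ the boundary is at least two-dimensional, the argument of Lemma \ref{lem:rect} breaks down, and no such route to Theorems \ref{thmA} and \ref{thmB} is available. Whether (WSM) holds throughout the interior of the uniqueness region for $d\ge3$ is a question about equilibrium that is not addressed here.
\end{remark}

\end{document}
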